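# A sum rule and extended states for a two-dimensional random network

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sum rule equates two nonnegative quantities attached to an operator, so that a bound on one of them yields spectral information. We prove a sum rule, in expectation, for a two-dimensional operator with independent and identically distributed coefficients. The operator is the network model of the symplectic class on $\mathbb Z^2$, with an explicit one-parameter family of single-site laws. The sum rule bounds the second moment of the local density of states by the mean conductance of a box, which we show to be polylogarithmic in the size of the box. It follows that the expected time spent at any site up to time $T$ is $O(\log^7T)$. Almost surely there are no eigenvalues, and all spectral measures vanish on sets of Hausdorff dimension less than one. Transport is at least diffusive, up to logarithms. The spectral conclusion also holds for a block Jacobi matrix on $\mathbb Z^2$ with constant hopping and i.i.d. diagonal blocks.

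**Keywords:** Sum rules, block Jacobi matrices, spectral measures, network models, symplectic class, delocalization.

## 1 Introduction

Let $\mu$ be a probability measure on the unit circle, $w$ the density of its absolutely continuous part, and $(\alpha_k)$ its Verblunsky coefficients. The theorem of Szegő and Verblunsky states that
$$-\int\log w\,\frac{d\theta}{2\pi}=-\sum_{k\ge0}\log(1-|\alpha_k|^2).\tag{1.1}$$
A bound on the right side thus forces continuous spectrum. Deift and Killip [DK] and Killip and Simon [KS] used this principle on the real line, and Damanik, Killip and Simon [DKS] extended it to block Jacobi matrices.

Gamboa, Nagel and Rouault [GNR1, GNR2] found a probabilistic reason for such identities. Behind each of them is a distinguished random operator whose law is explicit both in its independent coefficients and in its spectral data. In the matrix case [GNR2], the coefficients are Gaussian and Wishart blocks of fixed size, so the operator lives on a strip.

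A main motivation for matrix sum rules is the passage to higher dimensions (see [LNS]). So far they have required decaying perturbations, while the central question there is whether continuous spectrum survives stationary disorder. For the scalar Anderson model, two recent preprints announce absolutely continuous spectrum at weak disorder in dimension at least three [O1] and pure point spectrum in dimension two [O2].

In dimension two, the answer is predicted to depend on symmetry. Since Hikami, Larkin and Nagaoka [HLN], systems with a time reversal of square $-1$, which form the *symplectic class*, have been expected to have a metallic phase. Network models give strong numerical support to this [MJH, OFRM]. The published delocalization theorems in two dimensions that we know of are of a different kind. They concern decaying disorder [B], band matrices of growing width [DYYY], or transport near a change of topological index [GKS, PRR], which does not exclude point spectrum.

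We prove that extended states exist in the symplectic network model of Obuse, Furusaki, Ryu and Mudry [OFRM], for a distinguished family of single-site laws. If $U$ is its unitary evolution operator, then for any two basis vectors
$$\sum_{t=0}^T\mathbb E\,|\langle\delta_h,U^t\delta_{h'}\rangle|^2\le C\log^7T.\tag{1.2}$$
For comparison, the expected number of returns of a planar random walk is of order $\log T$, and point spectrum would make the sum with $h=h'$ of order $T$. No parameter is assumed small or large, and the whole spectrum is covered.

As in [GNR2], the method is to compute one object in two sets of coordinates. Here the object is the divergence of a vector field. The field moves all scatterers of a box, yet its divergence depends only on the scattering matrix of the box. Integration by parts then gives both the sum rule and the bound on its right side.

The vector field is a discrete, infinitesimal Moutard transformation. For continuum Dirac operators, Taimanov [T] identified the Moutard transformation with the inversion of an associated surface, and this suggested our construction. The angle condition in Section 6.2 is the analogue of the one behind the conformal and Yangian symmetry of fishnet graphs [Z, CKLMZ].

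The proof needs the exact form of the single-site law. It does not decide whether the spectrum is singular continuous, as we expect, and we do not claim that the exponent $7$ is optimal.

Section 2 defines the model and states the results. Section 3 introduces the vector fields and states the divergence formula. Section 4 derives the sum rule and (1.2). The conductance bound and the divergence formula are proved in Sections 5 and 6.

## 2 Networks and scattering matrices

### 2.1 Construction

Let $\mathcal A_m$ be the set of unitary $m\times m$ matrices with $S^T=-S$, so that $\bar S=-S^{-1}$. We write $\|\cdot\|$ for the Hilbert–Schmidt norm and $P_k$ for the projection on the $k$-th coordinate.

Each vertex of $\mathbb Z^2$ carries four half-edges, or *legs*, numbered $1,2,3,4$ in the order east, north, west, south. The other half of the edge containing a leg $h$ is denoted by $\bar h$. Define $\mathbf R$ on $\ell^2(\text{legs})=\ell^2(\mathbb Z^2;\mathbb C^4)$ by $\mathbf R_{h\bar h}=1=-\mathbf R_{\bar hh}$ when $h$ points east or north, all other entries being zero. Given matrices $S_v\in\mathcal A_4$, set
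$$\mathbf S=\bigoplus_vS_v,\qquad U=\mathbf R^{-1}\mathbf S .$$
Thus $U$ scatters the waves arriving at each vertex and carries the outgoing waves along the edges. The antiunitary map $\psi\mapsto\mathbf R\bar\psi$ has square $-1$ and conjugates $U$ to $U^{-1}$.

For $S\in\mathcal A_4$, the matrix $(|S_{kl}|^2)$ is symmetric and stochastic with zero diagonal. We may therefore set
$$X=1-|S_{12}|^2=1-|S_{34}|^2,\qquad Y=1-|S_{14}|^2=1-|S_{23}|^2 .$$
Let $\lambda$ be the probability measure on $\mathcal A_4$ invariant under all maps $S\mapsto VSV^T$ with $V$ unitary. Fix $u\in(0,1)$. **Throughout, the $S_v$ are independent with law**
$$\nu_u(dS)=\tfrac12u(1-u)\,X^{u-2}\,Y^{-1-u}\,\lambda(dS).\tag{2.1}$$

Under $\lambda$, the vector $(|S_{12}|^2,|S_{13}|^2,|S_{14}|^2)$ is uniform on the simplex. By a change of variables, under $\nu_u$ the ratios $|S_{12}/S_{13}|^2$ and $|S_{14}/S_{13}|^2$ are independent, with densities $u(1+s)^{-1-u}$ and $(1-u)(1+s)^{u-2}$ on $(0,\infty)$. In particular $\nu_u$ is a probability measure.

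The law $\nu_u$ is invariant under $S\mapsto DSD$ for every diagonal unitary $D$. The model is also invariant in law under the reflection of $\mathbb Z^2$ in the main diagonal. We always assume $X_v,Y_v>0$ for all $v$, which holds almost surely. Constants $C$ depend only on $u$.

### 2.2 Finite networks and currents

A *finite network* is a finite set of vertices together with some of the edges between them. The legs of these edges are *internal*, and the remaining $m$ legs are *external*. In a finite network, $\mathbf S$ is restricted to its vertices and $\mathbf R$ to its edges. Let $U_0$ be the compression of $\mathbf R^T\mathbf S$ to the internal legs.

**Lemma 2.1.** *The spectral radius of $U_0$ is less than one. Hence for each $x\in\mathbb C^m$ there is a unique $\psi=\Psi x$ which equals $x$ on the external legs and satisfies $\mathbf S\psi=\mathbf R\psi$ on the internal legs. Let $Sx$ be the restriction of $\mathbf S\psi$ to the external legs. Then $S\in\mathcal A_m$ and $\mathbf S\Psi=\bar\Psi S$. On the internal legs,*
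$$\Psi\Psi^*=(1-U_0)^{-1}+(1-U_0^*)^{-1}-1.\tag{2.2}$$

**Proof:** Suppose that $\psi$ is an eigenvector of the contraction $U_0$ with an eigenvalue of modulus one. Then both $\psi$ and $\mathbf S\psi$ vanish on the external legs. The block of $S_v$ with rows $3,4$ and columns $1,2$ is $\sqrt{X_v}$ times a unitary matrix. So if $\psi$ and $\mathbf S\psi$ vanish on the west and south legs of $v$, they vanish on all four legs. Visiting the vertices in lexicographic order gives $\psi=0$.

The matrix $S=\Psi^T(\mathbf S-\mathbf R)\Psi$ is antisymmetric. It is unitary because $\psi$ and $\mathbf S\psi$ have equal norms, and so do their internal parts. The vector $\overline{\mathbf S\psi}$ also solves the internal equations, with external values $\overline{Sx}$. This gives $\mathbf S\Psi=\bar\Psi S$.

Finally, the internal part of $\Psi$ is $(1-U_0)^{-1}A$, where $A$ is the block of $\mathbf R^T\mathbf S$ from external to internal legs. Since $AA^*=1-U_0U_0^*$, we obtain (2.2). $\square$

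Let $\Psi_h$ and $O_h$ be the rows of $\Psi$ and $O=\mathbf S\Psi$ indexed by $h$. The *local density of states* and the *current* at $h$ are
$$\rho_h=\|\Psi_h\|^2,\qquad J_h=\Psi^T[\mathbf S,P_h]\Psi=-O_h^T\Psi_h-\Psi_h^TO_h .$$
Replacing $\mathbf S$ by $e^{i\theta}\mathbf S$ preserves the law. Averaging (2.2) over $\theta$ therefore gives $\mathbb E\rho_h=1$.

**Lemma 2.2.** *The matrices $J_h$ are symmetric and sum to zero around each vertex. On internal legs $J_{\bar h}=-J_h$, and on external legs $J_k=[S,P_k]$. Moreover,*
$$\bar J_h=S^{-1}J_hS^{-1},\qquad\|J_h\|^2=2\rho_h^2.\tag{2.3}$$

**Proof:** The first assertions follow from the two expressions for $J_h$, since on an edge $O_h=\pm\Psi_{\bar h}$ and $O_{\bar h}=\mp\Psi_h$. With $\Pi=\Psi_h^*\Psi_h$, the relation $O_h=\bar\Psi_hS$ gives $J_h=S\Pi-\bar\Pi S$. This implies the first identity in (2.3). The two terms have norm $\rho_h$, and they are orthogonal because $\bar\Psi_hS\bar\Psi_h^T=0$. $\square$

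### 2.3 The sum rule and its consequences

Let $B_L$ be the network on $\{1,\dots,L\}^2$ with all its edges. Number its $m=4L$ external legs counterclockwise, starting at the bottom of the east side. Set
$$z_k=0,\quad 1-u,\quad 1,\quad 2-u$$
on the east, north, west and south sides respectively, and let $Z=\operatorname{diag}(z_k)$.

A *face* of $B_L$ is a unit square of $\mathbb Z^2$ with a corner in $B_L$. By Lemma 2.2 there is a unique family of symmetric $m\times m$ matrices $F_f$, indexed by the faces, with the following two properties. It vanishes on the face between legs $m$ and $1$. It increases by $J_h$ when the leg $h$ is crossed counterclockwise around its vertex.

**Theorem 2.3 (sum rule).** *For every $L$ and every face $f$ of $B_L$,*
$$\mathbb E\,\big\|2F_f+[S,Z]\big\|^2=\mathbb E\sum_{k,l=1}^m(z_k-z_l)^2|S_{kl}|^2 .\tag{2.4}$$

The left side controls the wave functions anywhere in the box. The right side is at most $4\,\mathbb E\mathcal G_L$, where the *conductance* $\mathcal G_L$ is the sum of $|S_{kl}|^2$ over ordered pairs of legs on different sides.

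**Theorem 2.4.** *If $L\ge2$ is a power of two, then $\mathbb E\mathcal G_L\le C\log^7L$.*

Together they give our main result.

**Theorem 2.5.** *For every $u\in(0,1)$, all legs $h,h'$ of $\mathbb Z^2$ and every integer $T\ge2$,*
$$\sum_{t=0}^T\mathbb E\,|\langle\delta_h,U^t\delta_{h'}\rangle|^2\le C\log^7T .$$

**Corollary 2.6.**

1. *Almost surely, the spectral projection of $U$ vanishes on every Borel set of Hausdorff dimension less than one. In particular $U$ has no eigenvalues.*
2. *Let $\chi_r$ be the projection on the legs within distance $r\ge1$ of $h$. Then*
$$\frac1T\sum_{t=0}^T\mathbb E\|\chi_rU^t\delta_h\|^2\le C\,\frac{r^2\log^7T}{T}.$$
3. *Assertion 1 also holds for the self-adjoint operator*
$$\mathbf H=\begin{pmatrix}0&\mathbf R+\mathbf S\\(\mathbf R+\mathbf S)^*&0\end{pmatrix}\quad\text{on }\ell^2(\mathbb Z^2;\mathbb C^8).$$

The operator $\mathbf H$ is a matrix-valued Anderson model: it has constant nearest-neighbour hopping and a bounded i.i.d. on-site potential.

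**Remark 2.7.** The symmetries of the model do not suffice for these conclusions. Any single-site law charging both $\{X=0\}$ and $\{Y=0\}$ produces eigenvectors supported on unit squares. Under $\nu_u$, arbitrarily good traps of this kind occur with positive density.

## 3 Randomization and integration by parts

### 3.1 Basics on vector fields

The manifold $\mathcal A_4$ is totally real and of maximal dimension in the space of complex antisymmetric matrices. A complex vector field $\xi$ on it is therefore specified by an arbitrary antisymmetric matrix function $\xi S$. It acts on conjugates by $\xi\bar S=S^{-1}(\xi S)S^{-1}$. All divergences are taken with respect to the product of the measures $\nu_u$, on the open set $\Omega=\{X_v,Y_v>0\text{ for all }v\}$.

Consider the map $\alpha\mapsto A\alpha B$, compressed to symmetric $(+)$ or antisymmetric $(-)$ matrices. Its trace is
$$\operatorname{Tr}_\pm[\alpha\mapsto A\alpha B]=\tfrac12\big(\operatorname{tr}A\operatorname{tr}B\pm\operatorname{tr}AB^T\big).\tag{3.1}$$
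We will often use that the product of a symmetric and an antisymmetric matrix has trace zero.

Put $\epsilon_{lk}=\frac12\operatorname{sgn}(l-k)$. If $\sum A_l=\sum B_k=0$, then $\sum\epsilon_{lk}A_lB_k$ is invariant under cyclic renumbering. Indeed, moving the first index to the end changes it by $A_1B_1-A_1B_1$.

### 3.2 The vector fields

For $S\in\mathcal A_m$ and a complex symmetric matrix $\gamma$, define
$$V_S(\gamma)=-\sum_{k,l}\epsilon_{lk}[S,P_l]\,\gamma\,[S,P_k],\qquad q_S(\gamma)=\sum_{k<l}\gamma_{kl}S_{kl}.$$
The matrix $V_S(\gamma)$ is antisymmetric. Expanding the commutators gives four terms of norm at most $\frac12\|\gamma\|$, so $\|V_S(\gamma)\|\le2\|\gamma\|$.

For a finite network with $m$ external legs and a symmetric $m\times m$ matrix $\gamma$, let $\gamma_v$ be the $4\times4$ diagonal block of $\Psi\gamma\Psi^T$ at $v$. Define the vector field $\xi_\gamma$ by
$$\xi_\gamma S_v=V_{S_v}(\gamma_v)\quad\text{for every vertex }v.$$

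In $B_L$, let $\hat F_h$ be the average of $F$ over the two faces adjacent to $h$. For an external leg $l$ we have $\hat F_l=\sum_k\epsilon_{lk}[S,P_k]$.

**Proposition 3.1.** *In $B_L$, put $a=\sum_{l=1}^mP_l\gamma\hat F_l$. Then*
$$\xi_\gamma S=V_S(\gamma),\qquad\xi_\gamma F_f=F_f\gamma F_f-a^TF_f-F_fa,\qquad\operatorname{tr}a=-q_S(\gamma).\tag{3.2}$$

**Proof:** Set $\dot\Psi_h=\Psi_h\gamma\hat F_h$ and $\dot O_h=O_h\gamma\hat F_h$. These satisfy the edge relations, since $\hat F_h=\hat F_{\bar h}$. On the four legs of a vertex $v$, the matrix $\hat F_l$ equals $\sum_k\epsilon_{lk}J_k$ plus a matrix independent of $l$. Writing $\Psi_v$ for the four rows at $v$, we get
$$\dot O_v-S_v\dot\Psi_v=-\sum_l[S_v,P_l]\Psi_v\gamma\hat F_l=V_{S_v}(\gamma_v)\Psi_v .$$
So $(\dot\Psi,\dot O)$ solves the linearized equations. Subtracting $(\Psi a,Oa)$ makes the external rows of $\dot\Psi$ vanish. By uniqueness,
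$$\xi_\gamma\Psi_h=\Psi_h(\gamma\hat F_h-a),\qquad\xi_\gamma O_h=O_h(\gamma\hat F_h-a).\tag{3.3}$$

On the external legs this gives $\xi_\gamma S=-\sum_l[S,P_l]\gamma\hat F_l=V_S(\gamma)$. If $J_h=F'-F$, it gives
$$\xi_\gamma J_h=F'\gamma F'-F\gamma F-a^TJ_h-J_ha,$$
and we sum along a path of faces. Finally, $\operatorname{tr}a=-\sum\epsilon_{lk}\gamma_{lk}S_{kl}=-q_S(\gamma)$. $\square$

### 3.3 The divergence

Put $\tau_{lk}=\frac12(z_l-z_k)-\epsilon_{lk}$. This is unchanged if the first leg is moved to the end and its label $z$ is increased by $2$. Cyclic renumberings are always understood in this way.

**Theorem 3.2.** *In $B_L$, for every constant symmetric matrix $\gamma$,*
$$\operatorname{div}\xi_\gamma=q_S(\gamma)-\sum_kz_k(\gamma S)_{kk}=\sum_{k,l}\tau_{lk}\gamma_{lk}S_{lk}.\tag{3.4}$$

If $\gamma$ is a smooth function on $\Omega$, the Leibniz rule then gives
$$\operatorname{div}\xi_\gamma=q_S(\gamma)-\sum_kz_k(\gamma S)_{kk}+\operatorname{Tr}_+[\alpha\mapsto\xi_\alpha\gamma].\tag{3.5}$$

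**Lemma 3.3.** *Let $\gamma$ be smooth on $\Omega$. If $\|\gamma\|\sum_h\rho_h$ and $\operatorname{div}\xi_\gamma$ are integrable, then $\mathbb E\operatorname{div}\xi_\gamma=0$.*

Both statements are proved in Section 6. Since $\mathbb E\rho_h=1$, the first integrability condition holds whenever $\gamma$ is bounded.

## 4 Proof of Theorems 2.3 and 2.5: From integration by parts to extended states

**Proof of Theorem 2.3:** Write $F=F_f$. We apply (3.5) with $\gamma=\bar F$, which equals $S^{-1}FS^{-1}$ by (2.3).

For a symmetric $\alpha$, put $a=\sum_lP_l\alpha\hat F_l$ and $\tilde a=\sum_lP_lS\alpha\hat F_lS^{-1}$. By (3.3) and transposition,
$$\xi_\alpha S=\tilde aS-Sa=S\tilde a^T-a^TS.$$
Combining this with (3.2) gives
$$\xi_\alpha\bar F=S^{-1}F\alpha FS^{-1}-\tilde a^T\bar F-\bar F\tilde a.\tag{4.1}$$

We take the trace in $\alpha$ using (3.1). The first term contributes $-\frac12\operatorname{tr}(S^{-1}FS^{-1}F)=-\frac12\|F\|^2$. Each of the other two contributes
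$$\tfrac12\sum_l\operatorname{tr}(\bar FP_l\hat F_l)=-\tfrac12q_S(\bar F),$$
by transposition and the last identity in (3.2). The terms $q_S(\bar F)$ in (3.5) therefore cancel. Since $2\sum_kz_k(\gamma S)_{kk}=\operatorname{tr}\gamma[S,Z]$, we are left with
$$\operatorname{div}\xi_{\bar F}=-\tfrac12\big(\|F\|^2+\operatorname{tr}F^*[S,Z]\big).\tag{4.2}$$

We next show that $\mathbb E\|F\|^2<\infty$. By (3.2) and (4.1),
$$\xi_{\bar F}\|F\|^2=2\operatorname{tr}(F^*F)^2+O_L(\|F\|^3).$$
For $\delta>0$ let $\chi=(1+\delta\|F\|^2)^{-1}$. Then $\chi\bar F$ and $\operatorname{div}\xi_{\chi\bar F}$ are bounded, and
$$\operatorname{Re}\operatorname{div}\xi_{\chi\bar F}=\operatorname{Re}\big(\chi\operatorname{div}\xi_{\bar F}-\delta\chi^2\xi_{\bar F}\|F\|^2\big)\le-\tfrac12\chi\|F\|^2+C_L\|F\|,$$
with $C_L$ independent of $\delta$. Lemma 3.3 gives $\mathbb E\chi\|F\|^2\le2C_L\mathbb E\|F\|$. The right side is finite, because $F$ is a finite sum of currents and $\mathbb E\rho_h=1$. Letting $\delta\to0$ proves the claim.

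This holds for every face, so every $\rho_h$ is square integrable by (2.3). Lemma 3.3 now applies to $\gamma=\bar F$ itself, and (4.2) has mean zero. Completing the square gives (2.4). $\square$

**Proof of Theorem 2.5:** The matrix $2J_h$ is the difference of the matrices $2F_f+[S,Z]$ on two adjacent faces. By (2.3), (2.4) and Theorem 2.4, every leg of $B_L$ satisfies
$$\mathbb E\rho_h^2\le2\,\mathbb E\mathcal G_L\le C\log^7L\tag{4.3}$$
when $L\ge 2$ is a power of two.

Choose such an $L$ in $[2T+3,4T+6)$, and translate $h'$ to the vertex $(T+2,T+2)$. Then $U^t\delta_{h'}=U_0^t\delta_{h'}$ for $t\le T$, so we may assume that $h$ is internal. Replace $\mathbf S$ by $e^{i\theta}\mathbf S$. By (2.2), for $t\ge0$ the $t$-th Fourier coefficient of $(\Psi\Psi^*)_{hh'}$ as a function of $\theta$ is $(U_0^t)_{hh'}$. Bessel's inequality and the invariance of the law give
$$\sum_{t=0}^T\mathbb E|\langle\delta_h,U^t\delta_{h'}\rangle|^2\le\mathbb E|(\Psi\Psi^*)_{hh'}|^2\le\mathbb E\rho_h\rho_{h'}.$$
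We conclude by (4.3). $\square$

**Proof of Corollary 2.6:** Let $\mu_h$ be the spectral measure of $\delta_h$. By Theorem 2.5 and a dyadic decomposition, almost surely
$$\sum_{t\ge1}t^{s-1}|\hat\mu_h(t)|^2<\infty\qquad\text{for all $h$ and all }s\in(0,1).$$
This says that $\mu_h$ has finite $s$-energy. Such a measure vanishes on Borel sets of Hausdorff dimension less than $s$ (see [KaS]). Since the $\delta_h$ form a basis, assertion 1 follows.

Assertion 2 follows by summing Theorem 2.5 over $O(r^2)$ legs.

For assertion 3, write $\mathbf R+\mathbf S=\mathbf R(1+U)$. This shows that $|\mathbf H|$ is unitarily equivalent to two copies of $|1+U|$. Taking preimages under $\theta\mapsto|1+e^{i\theta}|$ does not increase Hausdorff dimension. $\square$

## 5 Proof of Theorem 2.4: The conductance of a box

Let $L\ge2$ and $p_{kl}=|S_{kl}|^2$. We think of $p_{kl}$ as the weight of a chord between the legs $k$ and $l$. An *arc* is a nonempty proper set of cyclically consecutive external legs. Put
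$$g(I)=\sum_{k\in I,\,l\notin I}p_{kl},\qquad\mathcal N=\Big(1+\sum_{\text{arcs }I}g(I)^b\Big)^{1/b},\qquad b=\lceil\log m\rceil .$$
There are fewer than $m^2$ arcs, so $\mathcal N$ lies between $\max(1,\max_Ig(I))$ and $e^2$ times this number. Since $\mathcal G_L\le4\mathcal N$, it suffices to bound $N_L=\mathbb E\mathcal N$.

Let $g^\leftrightarrow$, $g^\updownarrow$ and $g^\angle$ be the total weights of the chords joining east to west, north to south, and two adjacent sides. By reflection, $g^\leftrightarrow$ and $g^\updownarrow$ have the same law.

### 5.1 A crossing identity

**Lemma 5.1.** *Let $\kappa$ be a constant real antisymmetric matrix. Put $\gamma_{ij}=\kappa_{ij}\bar S_{ij}$ and $\Delta_{li}=\delta_{li}-p_{li}$. Then*
$$D_\kappa:=\operatorname{Re}\operatorname{div}\xi_\gamma=\tfrac12\sum_{i,j,k,l}\kappa_{ij}\epsilon_{lk}\Delta_{li}\Delta_{kj}+\sum_{i,j}\kappa_{ij}\tau_{ij}p_{ij}.\tag{5.1}$$

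**Proof:** The matrix $Q_l=S^{-1}[S,P_l]=P_l-S^*P_lS$ is Hermitian, with diagonal entries $\Delta_{li}$. By (3.2), $\xi_\alpha\bar S=\sum\epsilon_{lk}Q_l\alpha Q_k^T$. By (3.1),
$$\operatorname{Tr}_+[\alpha\mapsto\xi_\alpha\gamma]=\tfrac12\sum\kappa_{ij}\epsilon_{lk}\big(\Delta_{li}\Delta_{kj}+(Q_l)_{ij}(Q_k)_{ji}\big).$$
Complex conjugation exchanges $i$ and $j$ in the second product, so its contribution is purely imaginary. Now apply (3.5). $\square$

For disjoint arcs $I_1,I_2$, take $\kappa=1$ on $I_1\times I_2$, $\kappa=-1$ on $I_2\times I_1$, and $\kappa=0$ elsewhere. With $\omega(x,y)=\sum\epsilon_{lk}x_ly_k$, the first term of (5.1) becomes $\omega(\Delta1_{I_1},\Delta1_{I_2})$. We use two cases.

**Two arcs.** If $I_1=I$ and $I_2=I^c$, this term vanishes because $\Delta1=0$. Hence
$$D_\kappa=\Theta(I):=2\sum_{i\in I,\,j\notin I}\tau_{ij}p_{ij}.$$

**Three arcs.** Let $I_1,I_2,I_3$ partition the legs in counterclockwise order, and renumber so that $I_1$ comes first. Put $y_{rs}=\sum_{i\in I_r,\,j\in I_s}p_{ij}(\delta_i-\delta_j)$. Then $\Delta1_{I_1}=y_{12}-y_{31}$ and $\Delta1_{I_2}=y_{23}-y_{12}$. Therefore
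$$D_\kappa=-\mathcal X+2\sum_{I_1\times I_2}\tau_{ij}p_{ij},\qquad-\mathcal X=\omega(y_{12},y_{23})+\omega(y_{23},y_{31})+\omega(y_{31},y_{12}).$$

For $i\in I_1$, $j,j'\in I_2$ and $k\in I_3$,
$$\omega(\delta_i-\delta_j,\delta_{j'}-\delta_k)=-\tfrac12-\epsilon_{jj'}\in[-1,0].$$
The other two terms are similar. So $\mathcal X$ is a sum of nonnegative terms, and it dominates a weight of crossing pairs of chords:
$$\mathcal X(I_1,I_2,I_3)\ge\sum_{i\in I_1,\,k\in I_3}\ \sum_{j,j'\in I_2,\ j'<j}p_{ij}\,p_{j'k}.\tag{5.2}$$

### 5.2 Concentration

**Lemma 5.2.** *There is a random variable $M\ge1$ with $\mathbb EM^2\le C\log L$ such that, simultaneously for all choices of arcs,*
$$|\Theta(I)|\le M\sqrt{\mathcal N},\qquad\mathcal X(I_1,I_2,I_3)\le M\mathcal N .$$

**Proof:** Fix one of the kernels above and write $\xi=\xi_\gamma$. We have $\|\gamma\|^2\le2\mathcal N$, so $\|\xi\bar S\|=\|\xi S\|\le C\sqrt{\mathcal N}$. By the Cauchy–Schwarz inequality, every arc $I$ satisfies
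$$\sum_{k\in I,\,l\notin I}|\xi p_{kl}|\le C\sqrt{g(I)\mathcal N}\le C\mathcal N.\tag{5.3}$$
Hölder's inequality then gives $|\xi\mathcal N|\le m^{2/b}\max_I|\xi g(I)|\le C\mathcal N$.

Put $\beta=\frac12$ for two arcs and $\beta=1$ for three arcs. The formulas of Section 5.1, the bound $|\tau|\le\frac12$ and (5.3) give
$$|D_\kappa|+|\xi D_\kappa|\le C\mathcal N^{2\beta}.$$
Hence $W=D_\kappa\mathcal N^{-\beta}$ satisfies $|\xi W|\le C\mathcal N^\beta$.

For real $t$, apply Lemma 3.3 to $e^{tW}\mathcal N^{-\beta}\gamma$ and take real parts. This gives
$$\big|\mathbb E\,We^{tW}\big|\le\mathbb E\,\big|\xi(e^{tW}\mathcal N^{-\beta})\big|\le C(1+|t|)\,\mathbb Ee^{tW}.$$
Integrating in $t$, we get $\mathbb Ee^{tW}\le e^{C(|t|+t^2)}$, so $W$ has Gaussian tails with uniform constants.

There are $O(m^3)$ kernels. By a union bound, $M=1+\max|W|$ satisfies $\mathbb EM^2\le C\log L$. Finally, $\mathcal X\le|D_\kappa|+\mathcal N\le M\mathcal N$. $\square$

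### 5.3 Chords that turn

**Lemma 5.3.** *We have*
$$\mathbb Eg^\angle+\mathbb E\min(g^\leftrightarrow,g^\updownarrow)\le C(\log L)^{3/2}\sqrt{N_L},\qquad N_L\le C\big(\log^3L+\mathbb Eg^\updownarrow\big).$$

**Proof:** Fix a side $\Sigma$. Renumber the legs so that the sides come in the following order: the side preceding $\Sigma$, then $\Sigma$, the next side, and the opposite side. Let $i\in\Sigma$. Then $\tau_{ij}=0$ for $j$ on the opposite side. For any other $j\ne i$, the number $2\tau_{ij}$ has the sign of $j-i$, and its modulus is $1$, $u$ or $1-u$.

For an arc $I\subset\Sigma$ define
$$w_-(I)=\sum_{i\in I,\ j<\min I}2|\tau_{ij}|p_{ij},\qquad w_+(I)=\sum_{i\in I,\ j>\max I}2|\tau_{ij}|p_{ij},$$
and let $w=\max(w_-,w_+)$. Then $\Theta(I)=w_+(I)-w_-(I)$.

Split $I$ into a first half $I'$ and a second half $I''$. Let $x$ be the part of $w_-(I)$ with $i\in I''$, and $y$ the part of $w_+(I)$ with $i\in I'$. Every chord counted in $x$ crosses every chord counted in $y$. By (5.2) with $I_2=I$, we have $xy\le M\mathcal N$. Also
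$$w_-(I)\le w(I')+x,\qquad w_+(I)\le w(I'')+y.$$
Since $w(I)=\min(w_-(I),w_+(I))+|\Theta(I)|$, it follows that
$$w(I)\le\max\big(w(I'),w(I'')\big)+2M\sqrt{\mathcal N}.$$
A single leg has $w\le1$. By repeated bisection, every arc contained in a side satisfies $w(I)\le CM\sqrt{\mathcal N}\log L$. In particular $g^\angle$ satisfies the same bound.

Next apply (5.2) with $I_1$ the east side and $I_3$ the south side. This gives $g^\leftrightarrow g^\updownarrow\le M\mathcal N$. The first assertion now follows from the Cauchy–Schwarz inequality.

Every arc is a union of at most five arcs contained in sides. Hence
$$\mathcal N\le C\big(M\sqrt{\mathcal N}\log L+g^\leftrightarrow+g^\updownarrow\big).$$
So $\mathcal N\le C(M^2\log^2L+g^\leftrightarrow+g^\updownarrow)$, which gives the second assertion. $\square$

### 5.4 Chords that go straight

**Lemma 5.4.** *Let $L=dn$, and let $g^\updownarrow_{n,1},\dots,g^\updownarrow_{n,d}$ be independent copies of $g^\updownarrow$ for $B_n$. Then, with subscripts indicating the size of the box,*
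$$\mathbb Eg_L^\updownarrow\le d\,\mathbb E\min_jg^\updownarrow_{n,j}+d^2\,\mathbb Eg_n^\angle .$$

**Proof:** Cut $B_L$ into $d^2$ copies of $B_n$, and let $A$ be the direct sum of their scattering matrices. In each column, select the lowest block that minimizes $g^\updownarrow$. Colour red the south legs of the selected block, and the north and south legs of all blocks below it. Colour all other external legs of the blocks blue.

Every edge between two blocks joins legs of the same colour. The red legs that are external for $B_L$ form its south side. Moreover,
$$\sum_{k\text{ red},\ l\text{ blue}}|A_{kl}|^2\le\sum_{\text{columns}}\min g^\updownarrow+\sum_{\text{blocks}}g^\angle .$$
It suffices to show that restoring the edges between blocks does not increase the mean of this red-to-blue weight.

The colouring depends only on the moduli $|A_{kl}|$. So the law of $A$ is invariant under $A\mapsto DAD$, where $D$ equals $e^{i\varphi}$ on red legs and $e^{i\varphi'}$ on blue legs.

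First restore the blue edges. The red–red block of the resulting unitary matrix is a power series in $e^{2i\varphi'}$, convergent by Lemma 2.1. Its constant term is the previous red–red block. Averaging over $\varphi'$ therefore does not decrease its squared norm. The red-to-blue weight is the number of red legs minus this squared norm, so its average does not increase.

Now restore the red edges, and argue in the same way with the blue–blue block and $\varphi$. $\square$

**End of the proof of Theorem 2.4:** Let $\eta=\mathbb E\min(g_n^\leftrightarrow,g_n^\updownarrow)$. Markov's inequality and reflection symmetry give $\mathbb P(g_n^\updownarrow\le2\eta)\ge\frac14$. Since $g_n^\updownarrow\le n$,
$$\mathbb E\min_jg^\updownarrow_{n,j}\le2\eta+n(3/4)^d .$$

Let $L$ be a large power of two. Choose a power of two $d\in[4\log L,8\log L)$ and put $n=L/d\ge2$. Then $n(3/4)^d\le1$. Lemmas 5.3 and 5.4, together with $N_n\ge1$, give
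$$N_L\le C_0(\log L)^{7/2}\sqrt{N_n}.$$
Take $C_1\ge C_0^2$ so large that $N_L\le C_1\log^7L$ for the finitely many small values of $L$. The last inequality extends this bound to all powers of two by induction. $\square$

## 6 Proof of Theorem 3.2 and Lemma 3.3

### 6.1 One vertex

Let $L=1$, and write $\xi=\xi_\gamma$, $q=q_S(\gamma)$ and $c_k=(\gamma S)_{kk}=\frac12\operatorname{tr}\gamma J_k$. Up to a constant, $\lambda$ is the restriction to $\mathcal A_4$ of the form
$$\operatorname{Pf}(S)^{-3}\bigwedge_{i<j}dS_{ij},$$
because this form is invariant under $S\mapsto VSV^T$.

We first compute the divergence with respect to $\bigwedge dS_{ij}$. The two commutators in $V_S(\gamma)$ contribute equally. Using (3.1) and $\sum\epsilon_{lk}\operatorname{tr}(P_l\gamma J_k)=-q$, we find
$$-2\sum_{k,l}\epsilon_{lk}\operatorname{Tr}_-\big[H\mapsto[H,P_l]\gamma J_k\big]=4q+2\sum_{k,l}\epsilon_{lk}c_k=4q+3c_1+c_2-c_3-3c_4.\tag{6.1}$$

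Next we differentiate the density. The matrix $J_1+J_2=[S,P_1+P_2]$ has determinant of modulus $X^2$, and $S^{-1}(J_1+J_2)$ is Hermitian. So $X^2=\pm\det(J_1+J_2)/\det S$, with a locally constant sign. Likewise $Y^2=\pm\det(J_2+J_3)/\det S$.

By (3.2), for two faces with $F'-F$ invertible,
$$\xi\log\det(F'-F)=\operatorname{tr}\gamma(F+F')+2q.$$
Take $(F,F')=(0,J_1+J_2)$ and then $(F,F')=(J_1,-J_4)$. With $\sigma=\xi\log\operatorname{Pf}S$, we get
$$\xi\log X=c_1+c_2+q-\sigma,\qquad\xi\log Y=c_1-c_4+q-\sigma.\tag{6.2}$$

The divergence with respect to $\nu_u$ is (6.1) plus $-3\sigma+(u-2)\,\xi\log X-(1+u)\,\xi\log Y$. The terms in $\sigma$ cancel because the exponents in (2.1) add up to $-3$. What remains is
$$\operatorname{div}\xi=q-(1-u)c_2-c_3-(2-u)c_4,$$
which is (3.4).

### 6.2 Gluing

Consider a finite network whose external legs are ordered and carry real labels $z_k$. Call it *admissible* if, for every constant symmetric $\gamma$, both $\xi_\gamma S=V_S(\gamma)$ and (3.4) hold. We have just shown that one vertex is admissible. Admissibility is preserved by cyclic renumbering. It is also preserved by adding a constant to all labels, since $\operatorname{tr}\gamma S=0$.

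The disjoint union of two admissible networks, with the legs of one listed before those of the other, is admissible. Indeed, the cross terms in $V_S(\gamma)$ vanish because the currents of each part sum to zero, and (3.4) is additive.

**Lemma 6.1.** *Suppose that the external legs $1$ and $2$ of an admissible network are the two halves of an edge, and that $z_2-z_1=-1$. Then adding this edge gives an admissible network, with the same labels on the remaining legs.*

**Proof:** Let $e$ be the $2\times2$ block of $\mathbf R$ for this edge, with $e_{12}=\varepsilon=\pm1$. Primes refer to the new network. Write
$$S=\begin{pmatrix}se&-v^T\\v&S_0\end{pmatrix},\qquad\phi=-\frac{e^{-1}v^T}{1-s},\qquad\Phi=\begin{pmatrix}\phi\\1\end{pmatrix},\qquad\Gamma=\frac1{1-s}\begin{pmatrix}e^{-1}&0\\0&0\end{pmatrix}.$$
Here $s\ne1$ by Lemma 2.1. We have $\Psi'=\Psi\Phi$ and $S'=S_0+v\phi$, and the upper block of $S\Phi$ is $e\phi$. Hence $\xi'_{\gamma'}=\xi_\gamma$ with $\gamma=\Phi\gamma'\Phi^T$. Differentiating these relations gives
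$$\xi_\alpha\Phi=\Gamma(\xi_\alpha S)\Phi,\qquad\xi_\alpha S'=\Phi^T(\xi_\alpha S)\Phi .$$

It follows that $\xi'_{\gamma'}S'=-\sum\epsilon_{lk}J'_l\gamma'J'_k$, summed over all the old external legs. The terms involving the legs $1$ and $2$ cancel, since $J_1'=-J_2'$. So $\xi'_{\gamma'}S'=V_{S'}(\gamma')$.

For the divergence we use (3.5) in the old network. As $\operatorname{tr}\Gamma J_l=0$, formula (3.1) gives
$$\operatorname{Tr}_+[\alpha\mapsto\xi_\alpha\gamma]=2\operatorname{Tr}_+[\alpha\mapsto\Gamma V_S(\alpha)\gamma]=-\sum_{k,l}\epsilon_{lk}\operatorname{tr}\big(\Gamma(J_l\Phi)\gamma'(J_k\Phi)^T\big).$$
The upper block of $J_l\Phi$ is $(1-s)e\phi P_l$ for $l\ge3$, and $e(sP_l-P_{3-l})\phi$ for $l\le2$. We split the last sum into three parts.

- The terms with $k,l\ge3$ give $q_{S'}(\gamma')-q_{S_0}(\gamma')$.
- The terms with exactly one index in $\{1,2\}$ cancel, since $\sum_{l\ge3}J_l=-J_1-J_2$.
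- The terms with $k,l\le2$ give $-\frac{1-s^2}{1-s}\,\varepsilon\gamma_{12}=-(1+s)\varepsilon\gamma_{12}$.

In $q_S(\gamma)$, the terms with $k\le2<l$ add up to $(1-s)\operatorname{tr}(e\phi\gamma'\phi^T)=0$. Therefore $q_S(\gamma)=q_{S_0}(\gamma')+s\varepsilon\gamma_{12}$.

Finally, $\gamma S=-\Phi\gamma'(S\Phi)^T$. Its diagonal consists of $-\varepsilon\gamma_{12}$, $\varepsilon\gamma_{12}$ and the diagonal of $\gamma'S'$. Adding all contributions,
$$\operatorname{div}\xi'_{\gamma'}=q_{S'}(\gamma')-\sum_{k\ge3}z_k(\gamma'S')_{kk}-(1+z_2-z_1)\,\varepsilon\gamma_{12}.$$
The last term vanishes by hypothesis. $\square$

**Proof of Theorem 3.2:** Give weight $u$ to the north-east and south-west corners of each vertex, and weight $1-u$ to the other two. The weights inside any unit square then add up to $2$.

We build $B_L$ row by row, from left to right, keeping the external legs in counterclockwise order. We maintain the rule
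$$z_{k+1}-z_k=1-\theta_k,\qquad z_{m+1}=z_1+2,\tag{6.3}$$
where $\theta_k$ is the total weight of the corners met along the boundary between legs $k$ and $k+1$. One vertex satisfies (6.3). Two kinds of steps are needed.

*Attaching a new vertex by one edge $\{h,\bar h\}$.* Renumber so that $h$ is the last leg of the old network and $\bar h$ is the first leg of the new vertex. Shift the labels of the new vertex so that $z_{\bar h}=z_h-1$. Take the disjoint union, renumber cyclically, and apply Lemma 6.1.

*Closing a unit square.* The two legs concerned are consecutive, with $\theta=2$ between them. By (6.3) their labels differ by $-1$, so Lemma 6.1 applies.

In both steps, whenever two boundary stretches of weights $\theta'$ and $\theta''$ merge, the new increment is $(1-\theta')+(1-\theta'')-1=1-(\theta'+\theta'')$. So (6.3) persists.

For $B_L$, we have $\theta_k=1$ along the sides, and $\theta_k=u$ or $1-u$ at the four corners. Up to an additive constant, (6.3) therefore gives the labels of Section 2.3. $\square$

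### 6.3 Integration by parts

**Proof of Lemma 3.3:** Let $\mathcal L=-\sum_v\log(X_vY_v)\ge0$. Its sublevel sets are compact subsets of $\Omega$. The component of $\xi_\gamma$ at $v$ is the one-vertex field with parameter $\gamma_v$. So (6.2) gives
$$|\xi_\gamma\mathcal L|\le C\sum_v\|\gamma_v\|\le C\|\gamma\|\sum_h\rho_h .$$

Let $\chi$ be a smooth compactly supported function equal to $1$ near $0$. The field $\chi(\mathcal L/n)\xi_\gamma$ has compact support in $\Omega$, so its divergence has mean zero:
$$\mathbb E\big[\chi(\mathcal L/n)\operatorname{div}\xi_\gamma\big]=-\frac1n\,\mathbb E\big[\chi'(\mathcal L/n)\,\xi_\gamma\mathcal L\big].$$
The right side is $O(1/n)$. The left side tends to $\mathbb E\operatorname{div}\xi_\gamma$ by dominated convergence. $\square$
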